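\documentclass[12pt,leqno,fleqn]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathscr M}
\newcommand{\HL}{\mathscr H}
\newcommand{\T}{\mathcal T}
\newcommand{\ee}{\mathrm e}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ave}[1]{\langle #1\rangle}

\begin{document}

\title[Discrete $k$-Spherical Maximal Averages]{Sharp $\ell^p(\Z^d)$-Bounds, Improving Properties and Sparse Bounds for Discrete $k$-Spherical Maximal Averages in Dimensions $d>2k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximal average over lattice points on $k$-spheres is bounded on $\ell^p(\Z^d)$ in the sharp range $p>\frac d{d-k}$, for every degree $k\ge2$ and every dimension $d\ge 2k+1$. In particular, it is bounded on $\ell^2(\Z^d)$ if and only if $d>2k$. In the same dimensions we obtain $\ell^p$-improving inequalities and sparse bounds. The proof uses Vojta's height inequality, established in a recent preprint of OpenAI, to transfer a counting problem from the integers to function fields.
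\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For integers $k\ge2$ and $\lambda\ge1$, let $\mathscr A_\lambda$ be the discrete $k$-spherical average on $\Z^d$,
\[
\mathscr A_\lambda f(x)=\lambda^{1-d/k}\sum_{n\in\Z^d:\ |n_1|^k+\dots+|n_d|^k=\lambda}f(x-n).
\]
The factor $\lambda^{d/k-1}$ is the expected order of the number of terms. Magyar, Stein, and Wainger settle the quadratic case in \cite{MSW}.

\begin{theorem}\label{T:MSW}
Let $k=2$ and $d\ge5$. Then $\sup_\lambda|\mathscr A_\lambda|$ is bounded on $\ell^p(\Z^d)$ for $\frac d{d-2}<p\le\infty$.
\end{theorem}

Kesler refines this to improving and sparse estimates in \cite{Kesler}. To state them, write $\ave f_{Q,p}=(|Q|^{-1}\sum_Q|f|^p)^{1/p}$ for a cube $Q\subset\Z^d$. Call a family $\mathcal S$ of cubes \emph{sparse} if there are pairwise disjoint sets $E_Q\subset Q$, $Q\in\mathcal S$, with $|E_Q|\ge\frac12 3^{-d}|Q|$. Let $\|T:(p,r)\|$ be the least constant $A$ such that
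\[
|\langle Tf,g\rangle|\le A\sup_{\mathcal S\text{ sparse}}\ \sum_{Q\in\mathcal S}\ave f_{Q,p}\ave g_{Q,r}|Q|
\]
for all finitely supported $f,g$. For $d>2k$, let $\mathcal R(d,k)$ be the open triangle with vertices
\[
(0,1),\qquad\Big(\frac{d-k}d,\frac kd\Big),\qquad\Big(\frac{d-k}d,\frac{d-k}d\Big).
\]

\begin{theorem}\label{T:Kesler}
Let $k=2$, $d\ge5$ and $(\frac1p,\frac1r)\in\mathcal R(d,2)$. Then
\[
\Big\|\sup_{N^2\le\lambda<4N^2}|\mathscr A_\lambda|\Big\|_{\ell^p\to\ell^{r'}}\le AN^{d(1/r'-1/p)},\qquad
\Big\|\sup_\lambda|\mathscr A_\lambda|:(p,r)\Big\|<\infty .
\]
\end{theorem}

We extend both theorems to all degrees. The arithmetic input is the height inequality conjectured by Vojta \cite[Conjecture 2.3]{Vojta} and proved by OpenAI in \cite[Theorem A]{OAI}. Only rational points are needed. We write $\hgt_D$ for a logarithmic Weil height attached to a divisor or line bundle $D$.

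\begin{theorem}\label{T:Vojta}
Let $X$ be a smooth, projective, geometrically integral variety over $\Q$, let $D$ be a reduced normal crossings divisor (possibly empty), let $H$ be ample, and let $\epsilon>0$. Fix a model over $\Z$, and let $n_D(P)$ be the sum of $\log q$ over the primes $q$ modulo which $P$ meets $D$. Then there are a proper closed subset $Z\supset D$ of $X$ and a constant $A$ such that
\[
\hgt_{K_X+D}(P)\le n_D(P)+\epsilon\hgt_H(P)+A\qquad\text{for all }P\in X(\Q)\setminus Z.
\]
\end{theorem}

The source \cite{OAI} is a preprint of December 2026, and we have not checked its proof. Every result below that rests on Proposition \ref{P:free}, including the next two theorems, depends on it.

Our first theorem is the analogue of Theorem \ref{T:MSW}.

\begin{theorem}\label{T:max}
Let $k\ge2$ and $d\ge2k+1$. Then $\sup_\lambda|\mathscr A_\lambda|$ is bounded on $\ell^p(\Z^d)$ if and only if $\frac d{d-k}<p\le\infty$. If $d\le2k$, it is unbounded on $\ell^p(\Z^d)$ for every $p\le2$.
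\end{theorem}

The proof applies to a larger operator. Let $F(n)=F_1(n_1)+\dots+F_d(n_d)$, where each $F_i\in\Z[t]$ has degree $k$, and write $|n|=\max_i|n_i|$. For $N\in\{1,2,4,\dots\}$ set
\[
\M_Nf(x)=N^{k-d}\sup_{\lambda\in\Z}\ \sum_{|n|\le N:\ F(n)=\lambda}|f(x-n)|.
\]
If $\lambda^{1/k}\le N<2\lambda^{1/k}$, then $|\mathscr A_\lambda f|$ is at most a constant times the sum of $\M_Nf$ over the forms $F=\pm n_1^k\pm\dots\pm n_d^k$. Our second theorem therefore contains the analogue of Theorem \ref{T:Kesler}.

\begin{theorem}\label{T:sparse}
Let $k\ge2$, $d\ge2k+1$ and $(\frac1p,\frac1r)\in\mathcal R(d,k)$. Then there is $A=A(F,p,r)$ such that
\begin{align}
\|\M_N\|_{\ell^p\to\ell^{r'}}&\le AN^{d(1/r'-1/p)}\quad\text{for all }N,\label{E:imp}\\
\big\|\sup_N\M_N:(p,r)\big\|&\le A.\label{E:sp}
\end{align}
For any $1\le p,r\le\infty$, estimate \eqref{E:imp} can hold only if $\max\{\frac1p+\frac kd,\frac1r+\frac k{pd}\}\le1$.
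\end{theorem}

\section{Discussion of Results}

For $k=2$, Ionescu \cite{Ionescu} proves a restricted weak-type bound at $p=\frac d{d-2}$, and Lai and Liu \cite{LL} prove the weak-type bound. Kesler, Lacey, and Mena \cite{KLM} enlarge the region in Theorem \ref{T:Kesler}. For $k\ge3$, Magyar \cite{Magyar} proves the maximal theorem on $\ell^2$ when $d$ is exponentially large in $k$. Hughes \cite{Hughes} lowers the dimension to a cubic function of $k$, and Anderson, Cook, Hughes, and Kumchev \cite{ACHK} lower it to a quadratic one. These results do not reach the conjectured exponent $\frac d{d-k}$. Theorem \ref{T:max} reaches it, and it decides boundedness on $\ell^p$ for every $p\le2$ in every dimension.

Those papers rely on pointwise bounds for Weyl sums, which for $k\ge3$ are far from square-root cancellation. Here an arbitrarily small power saving in Weyl's inequality suffices. The main work is done by the following count.

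\begin{theorem}\label{T:count}
Let $G(n)=G_1(n_1)+\dots+G_k(n_k)$, where each $G_i\in\Z[t]$ has degree $k\ge2$. For $h\in\Z^k$ set
\[
J_N(h)=\max_{m\in\Z}\#\{n\in\Z^k:\ |n|\le N,\ G(n+h)-G(n)=m\}.
\]
Then $\sum_{|h|\le N}J_N(h)\le AN^{k+\epsilon}$ for every $\epsilon>0$.
\end{theorem}

Fixing $m=0$ gives Hooley's Hypothesis $K^*$ \cite{Hooley}. For the maximal function it is essential that $m$ may depend on $h$. Over a function field this freedom costs nothing, because a system of polynomial equations has no larger dimension than the system of its leading forms. We therefore prove a transference principle, Proposition \ref{P:transfer}. It turns a large set of integer solutions into a large family of solutions over a function field, and it also preserves the size of a projection. The averages on $\Z^d$ are then factored into two blocks of $k$ coordinates and $d-2k$ single coordinates, and Theorem \ref{T:count} controls every factor.

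Several ideas come from earlier work.
\begin{itemize}
\item McKinnon \cite{McKinnon} derives upper bounds for rational points from Vojta's conjecture by applying it to pairs of nearby points.
\item Zhang and Zhang \cite{ZZ} apply Theorem \ref{T:Vojta} to many copies of a variety to bound logarithmic derivatives, in their work on toral eigenfunctions.
\item The tangent lattices of \S3 are those of Peyre \cite{Peyre}, and their short vectors are akin to Pasten's arithmetic derivatives \cite{Pasten}. The use of Frobenius in \S4 is Mori's.
\item Lemma \ref{L:ff} adapts a tangent space calculation of Sawin \cite{Sawin}.
\item The path counting in \S6 is Christ's method \cite{Christ}, used for discrete curves in \cite{Oberlin,DHV}. The organization of \S7 and \S8 follows \cite{MSW} and \cite{KLM}.
\end{itemize}

By \cite{BFP}, a $(p,p)$-sparse bound with $p<2$ gives boundedness on $\ell^2(w)$ whenever $w^{p'/(p'-2)}\in A_2$. Thus \eqref{E:sp} has the following weighted consequence.

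\begin{corollary}
Let $d\ge2k+1$. If $w^\tau\in A_2$ for some $\tau>\frac d{d-2k}$, then $\sup_\lambda|\mathscr A_\lambda|$ is bounded on $\ell^2(w)$.
\end{corollary}

We do not treat the weak-type endpoint, the exponents $p>2$ in dimensions $d\le2k$, or the thin region between $\mathcal R(d,k)$ and the necessary conditions of Theorem \ref{T:sparse}.

In \S3 we derive short tangent vectors from Theorem \ref{T:Vojta}. We prove the transference principle in \S4 and Theorem \ref{T:count} in \S5. Single-scale estimates occupy \S6, the circle method is applied in \S7, the positive parts of Theorems \ref{T:max} and \ref{T:sparse} are completed in \S8, and \S9 gives the counterexamples.

Constants $A$ may vary from line to line and never depend on $N$. We write $\ee(t)=e^{2\pi it}$.

\section{Tangent Lattices of Rational Points}

In \S3 and \S4, $N=N_\nu\to\infty$ is a sequence of integers, and we pass to subsequences freely. Varieties are projective, geometrically integral and defined over $\Q$ unless we say otherwise.

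A sequence $P=P_\nu\in X(\Q)$ is \emph{moderate} if an ample height of $P$ is $O(\log N)$. It is \emph{generic} if, in addition, each proper closed subset of $X$ contains only finitely many of its terms. Every moderate sequence has a subsequence that is generic in a closed subvariety. A generic sequence lifts to a generic sequence on any resolution.

Let $X$ be smooth and $P$ generic. Along a subsequence, the limit
\[
\alpha\cdot D=\lim\hgt_D(P)/\log N
\]
exists for every divisor $D$ on $X_{\overline\Q}$. It depends only on the numerical class of $D$, is Galois invariant, and is nonnegative for effective $D$. By the duality theorem of \cite{BDPP}, $\alpha$ lies in the closed cone of movable curve classes. We call $\alpha$ the \emph{class} of $P$.

Given a vector bundle $\mathcal V$ on $X$, fix a Euclidean metric on it and a coherent extension to a projective model of $X$ over $\Z$. Each $P\in X(\Q)$ then determines a lattice $\mathcal V_P$ in the real fiber. We use the following standard facts.
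\begin{itemize}
\item A map of bundles, or the differential of a morphism, increases lengths by a bounded factor. After multiplication by a fixed integer, it sends lattices into lattices.
\item $-\log\operatorname{covol}\mathcal V_P=\hgt_{\det\mathcal V}(P)+O(1)$.
\item If $P$ is moderate, the successive minima of $\mathcal V_P$ lie between $N^{-O(1)}$ and $N^{O(1)}$.
\end{itemize}
Write $\Lambda_P$ for the lattice of the tangent bundle. At a point $(1:y)\in\PP^a$ with $y\in\Z^a$, it is $\Z^a$ in affine coordinates, and a vector $v$ has coordinates of size at most $A(1+|y|^2)\|v\|$.

We quote two results from birational geometry.
\begin{enumerate}
\item[(CP)] \cite[Theorems 1.1 and 1.4]{CP}. Let $\alpha$ be a movable class on a complex projective manifold $X$. Let $\mathcal F\subset T_X$ be a saturated subsheaf with $\mu_{\alpha,\min}(\mathcal F)>0$ and $2\mu_{\alpha,\min}(\mathcal F)>\mu_{\alpha,\max}(T_X/\mathcal F)$. Then $\mathcal F$ is a foliation with algebraic leaves.
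\item[(ADK)] \cite[Theorem 1.1]{ADK}. A dominant morphism of projective varieties over a field of characteristic zero becomes toroidal after birational modifications of its source and target. The modifications can be taken smooth and projective, with normal crossings boundaries.
\end{enumerate}

\begin{prop}\label{P:free}
If $W$ is smooth and $P\in W(\Q)$ is generic, then all successive minima of $\Lambda_P$ are at most $N^{o(1)}$.
\end{prop}

\begin{proof}
Suppose not. Along a subsequence, the dual lattice contains a primitive vector of length at most $N^{-\delta}$, with $\delta>0$ fixed. Its span is a moderate point of the bundle of lines in $\Omega^1_W$, and the tautological line bundle $\mathcal L$ has height at least $\delta\log N-O(1)$ there. Let $X$ be a resolution of a subvariety in which these points are generic, and let $\alpha$ be their class. Since $X\to W$ is dominant, there is a nonzero map $\mathcal L\to\Omega^1_X$. As $\alpha\cdot\mathcal L>0$, we get $\mu_{\alpha,\min}(T_X)<0$.

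Let $\mathcal F$ be the part of the Harder--Narasimhan filtration of $T_X$ with positive $\alpha$-slopes, possibly zero. It is defined over $\Q$ because $\alpha$ is Galois invariant. The line bundle $\mathcal N=\det(T_X/\mathcal F)^{-1}$ satisfies
\begin{equation}\label{E:Npos}
\alpha\cdot\mathcal N>0.
\end{equation}
By (CP), $\mathcal F$ is generically the kernel of the differential of a dominant rational map $\pi:X\dashrightarrow Z$ over $\Q$. If $\mathcal F=0$, take the identity. With $z=\dim Z$, there is a map $\mathcal N\to\Omega_X^z$ whose image is generically spanned by the pullback of a top form on $Z$.

By (ADK) we may modify $X$ and $Z$ so that $\pi$ is a toroidal morphism of smooth varieties, with boundaries $D_X$ and $D$. We pull back $\mathcal N$, its map to $\Omega^z_X$, and our points $P$ to the new $X$. Put $E=(\pi^{-1}D)_{\rm red}$. We claim that
\begin{equation}\label{E:Nle}
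\pi^*(K_Z+D)-E-\mathcal N\quad\text{is linearly equivalent to an effective divisor.}
\end{equation}
Since $\pi$ is toroidal, $\pi^*\Omega_Z^1(\log D)$ is a subbundle of $\Omega^1_X(\log D_X)$. So a local generator of $K_Z+D$ pulls back to a nowhere vanishing logarithmic $z$-form $\omega$. Let $E_0$ be a component of $E$. The residue along $E_0$ is nonzero on that subbundle, as one sees from $d\log t$ for a local equation $t$ of $D$. Hence $\omega$ has a nonzero residue along $E_0$. A local section of $\mathcal N$ maps to a regular form $u\omega$, so $u$ is regular and vanishes along $E$. This proves \eqref{E:Nle}.

Apart from finitely many primes, if $\pi(P)$ meets $D$ modulo a prime, then $P$ meets $E$ modulo that prime. Thus $n_D(\pi(P))\le\hgt_E(P)+O(1)$. The sequence $\pi(P)$ is generic in $Z$, so Theorem \ref{T:Vojta} and \eqref{E:Nle} give
\[
\hgt_{\mathcal N}(P)\le\hgt_{K_Z+D}(\pi(P))-n_D(\pi(P))+O(1)\le o(\log N).
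\]
This contradicts \eqref{E:Npos}.
\end{proof}

Next we show that a morphism takes essentially no more values on rational points than its differential takes on short tangent vectors. Fix $\epsilon>0$. For a morphism $\phi:W\to\PP^a$, let $V_\phi(P)$ be the number of values of $d\phi$ on $\{v\in\Lambda_P:\|v\|\le N^\epsilon\}$.

\begin{lemma}\label{L:values}
Let $W$ be smooth and $\gamma\in\mathbb R$. Let $S=S_\nu\subset W(\Q)$ consist of points of height $O(\log N)$ with $\phi(P)=(1:y(P))$, where $y(P)\in\Z^a$ and $|y(P)|\le N$. If $V_\phi(P)\le N^\gamma$ for all $P\in S$, then $|\phi(S)|\le N^{\gamma+\epsilon}$ for large $\nu$.
\end{lemma}

\begin{proof}
Since $V_\phi\ge1$, we may assume $\gamma\ge0$. Suppose the conclusion fails along a subsequence, and discard points so that $\phi$ is injective on $S$. Put $t=3N$ and $c=\sum_{j=1}^at^jy_j$. Then $c$ is injective on $S$.

At each $P\in S$, the differential $dc$ takes at most $N^\gamma$ values on vectors of $\Lambda_P$ of length at most $N^\epsilon$. These values are rationals of size $N^{O(1)}$ with a fixed denominator. Each nonzero one is divisible by $O(1)$ primes in $[Q,2Q]$, where $Q=N^{\gamma+\epsilon/2}$. So there is a prime $q\in[Q,2Q]$ such that at least half of the points $P\in S$ satisfy
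\begin{equation}\label{E:noq}
v\in\Lambda_P,\quad\|v\|\le N^\epsilon,\quad dc(v)\in q\Z\qquad\Longrightarrow\qquad dc(v)=0.
\end{equation}
At least $\frac14N^{\epsilon/2}$ of these points have $c(P)=c_0+qu(P)$, with a common $0\le c_0<q$ and distinct integers $u(P)$.

Fix a large integer $l$. The number of available values of $u$ tends to infinity. We can therefore choose points $P_1,\dots,P_l$ among these so that $(u_1,\dots,u_l)$, with $u_i=u(P_i)$, is generic in $(\PP^1)^l$. Along a subsequence, the point
\[
(t,q,c_0,u_1,\dots,u_l,P_1,\dots,P_l)\in(\PP^1)^{3+l}\times W^l
\]
is generic in a subvariety. Let $Z$ be a resolution of that subvariety. The identities $\sum_jt^jy_j(P_i)=c_0+qu_i$ hold on $Z$, and $u_1,\dots,u_l$ are algebraically independent on $Z$.

By Proposition \ref{P:free}, the tangent lattice of $Z$ at our point contains vectors $w_1,\dots,w_l$ of length at most $N^{o(1)}$ whose images under $(du_1,\dots,du_l)$ are linearly independent. Multiply them by a fixed integer. Then $dt,dq,dc_0,du_i$ are integers on each $w_j$, and each $w_j$ projects into every $\Lambda_{P_i}$. The values of $dt,dq,dc_0$ on the $w_j$ are at most $N^{C+o(1)}$, where $C$ does not depend on $l$.

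Siegel's lemma now gives a nontrivial integer combination $w$ of the $w_j$ with
\[
dt(w)=dq(w)=dc_0(w)=0,\qquad\|w\|\le N^{3C/(l-3)+o(1)}.
\]
For some $i$ we have $du_i(w)\neq0$. The projection $v\in\Lambda_{P_i}$ of $w$ satisfies $dc(v)=q\,du_i(w)$, and $\|v\|\le N^\epsilon$ if $l$ was chosen large enough. This contradicts \eqref{E:noq}.
\end{proof}

\section{Transference to Function Fields}

We quote two more facts.
\begin{enumerate}
\item[(LX)] \cite{LX}. On a complex projective manifold, the rays spanned by irreducible curves that move in covering families are dense in the cone of movable curve classes.
\item[(M)] \cite[Theorem II.1.2]{Kollar}. Let $W$ be smooth and projective over an algebraically closed field, and let $C$ be a smooth projective curve of genus $g$. Every component of $\operatorname{Mor}(C,W)$ through $f$ has dimension at least $\deg f^*(-K_W)+(1-g)\dim W$.
\end{enumerate}

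\begin{prop}\label{P:transfer}
Let $\beta>0$, $\beta'\ge0$ and $a\le s$. Let $S=S_\nu\subset\Z^s\cap[-N,N]^s$ have at least $N^{\beta-o(1)}$ points, at most $N^{\beta-\beta'+o(1)}$ of which share their first $a$ coordinates. Fix finitely many integral forms in $x_0,\dots,x_s$ that vanish at $(1,x)$ for all $x\in S$.

Then for every $\epsilon>0$ there are a prime $\varpi>1/\epsilon$, a smooth projective connected curve $C$ of genus $g$ over $\overline{\mathbb F}_\varpi$, a line bundle $L$ on $C$ of degree $e>(g+1)/\epsilon$, and an irreducible variety $\mathcal X\subset H^0(C,L)^{s+1}$ such that:
\begin{enumerate}
\item the given forms vanish on $\mathcal X$;
\item $\dim\mathcal X\ge(\beta-\epsilon)e$;
\item the projection of $\mathcal X$ to $(x_0,\dots,x_a)$ has dimension at least $(\beta'-\epsilon)e$.
\end{enumerate}
\end{prop}

\begin{proof}
Identify $x$ with $(1:x)\in\PP^s$. Choose a closed set $Y\subset\PP^s$ that is minimal subject to $\limsup\log|S\cap Y|/\log N\ge\beta$. Pass to a subsequence on which $|S\cap Y|\ge N^{\beta-o(1)}$. By minimality, $Y$ is a variety on which the forms vanish. Moreover, each proper closed subset of $Y$ contains at most $N^{\beta-\delta}$ points of $S$ for large $\nu$, with $\delta>0$ depending on the subset.

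Let $\iota:W\to Y$ be a resolution on which the projection to $(x_0:\dots:x_a)$ is a morphism $\phi:W\to\PP^a$. After discarding a proper closed subset, we regard $S\cap Y$ as a set of points of $W$ of height $O(\log N)$. Below, $A$ may depend on $W$ but not on $\epsilon$. It suffices to prove (2) and (3) with $A\epsilon$ in place of $\epsilon$.

\emph{A point with many short tangent vectors.} By Lemma \ref{L:values}, at most $N^{\beta-\epsilon+o(1)}$ of our points have $V_\iota(P)\le N^{\beta-2\epsilon}$ or $V_\phi(P)\le N^{\beta'-2\epsilon}$. Hence there is a generic sequence $P$ for which both inequalities fail.

Let $\mu_1\le\dots\le\mu_m$ be the successive minima of the lattice $\Lambda_P\cap\ker d\phi$. This lattice has at least $A^{-1}\prod_j\max(1,1/\mu_j)$ vectors of length at most $N^\epsilon$. So the number of vectors of $\Lambda_P$ of length at most $2N^\epsilon$ is at least
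\[
V_\iota(P)\qquad\text{and at least}\qquad A^{-1}V_\phi(P)\prod_j\max(1,1/\mu_j).
\]
By Proposition \ref{P:free}, the same number is at most $AN^{\epsilon\dim W}/\operatorname{covol}\Lambda_P$. For large $\nu$ we obtain
\begin{equation}\label{E:hts}
\begin{aligned}
\hgt_{-K_W}(P)&\ge(\beta-A\epsilon)\log N,\\
\hgt_{-K_W}(P)-\sum_j\log^+(1/\mu_j)&\ge(\beta'-A\epsilon)\log N.
\end{aligned}
\end{equation}

\emph{A curve with the same numerical invariants.} Vectors realizing $\mu_1,\dots,\mu_m$ span a flag in the tangent space at $P$. By Cramer's rule and Minkowski's second theorem, the $\mu_j$ are $N^{O(1)}$, and the successive quotient lattices of the flag have covolumes comparable to $\mu_j$. In particular, the flags form a moderate sequence in a flag bundle of $T_W$.

Let $W'$ be a resolution of a subvariety in which this sequence is generic, and let $\alpha$ be its class. On $W'$, the pullback of $T_W$ has tautological subbundles $0=\mathcal E_0\subset\dots\subset\mathcal E_m$, and
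\[
\alpha\cdot(\mathcal E_j/\mathcal E_{j-1})=\lim\frac{\log(1/\mu_j)}{\log N},\qquad\alpha\cdot\mathcal O_{\PP^s}(1)\le1.
\]
Choose a dense open set $U\subset W$ on which $\iota$ is an embedding, $x_0\ne0$, and $d\phi$ has constant rank. Above $U$ we have $\mathcal E_m=\ker d\phi$.

By (LX) and \eqref{E:hts}, there are a smooth connected complex projective curve $C$, a morphism $C\to W'$ whose composite $f:C\to W$ meets $U$, and a number $e_0>0$ such that
\begin{equation}\label{E:degs}
\begin{aligned}
\deg f^*\mathcal O_{\PP^s}(1)&\le(1+\epsilon)e_0,\\
\deg f^*(-K_W)&\ge(\beta-A\epsilon)e_0,\\
\deg f^*(-K_W)-\sum_j\max\big(0,\deg(\mathcal E_j/\mathcal E_{j-1})|_C\big)&\ge(\beta'-A\epsilon)e_0.
\end{aligned}
\end{equation}
Spread all these data out over a finitely generated $\Z$-algebra, and specialize to a sufficiently general closed point of residue characteristic $\varpi>1/\epsilon$. Then precompose with an iterate of Frobenius. This preserves the genus $g$ and multiplies all degrees by the same power of $\varpi$. So we may assume that \eqref{E:degs} holds over $\overline{\mathbb F}_\varpi$, with $e_0/(g+1)$ as large as we wish.

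\emph{Deforming the curve.} Put $L=f^*\mathcal O_{\PP^s}(1)$ and $e=\deg L$. Prescribing this line bundle imposes at most $g=\dim\operatorname{Pic}^0C$ conditions on $\operatorname{Mor}(C,W)$. By (M), there is an irreducible family $\mathcal Y\ni f$ of morphisms that pull $\mathcal O_{\PP^s}(1)$ back to $L$, with
\[
\dim\mathcal Y\ge\deg f^*(-K_W)-Ag.
\]
The tangent space at $f$ to the fiber of $\operatorname{Mor}(C,W)\to\operatorname{Mor}(C,\PP^a)$ is $H^0(C,\mathcal E_m)$. Its dimension is at most $m$ plus the sum over $j$ in \eqref{E:degs}. Hence $\mathcal Y$ has dimension at least $(\beta-A\epsilon)e_0$, and its image in $\operatorname{Mor}(C,\PP^a)$ has dimension at least $(\beta'-A\epsilon)e_0$.

A general member of $\mathcal Y$ meets $U$. It is therefore determined by its coordinates $(x_0,\dots,x_s)\in H^0(L)^{s+1}$, which are defined up to a scalar. Its composite with $\phi$ is determined by $(x_0,\dots,x_a)$. Let $\mathcal X$ be the closure of the cone of these coordinate vectors. Since $e\le(1+\epsilon)e_0$, properties (1)--(3) follow. Finally, $(\beta-A\epsilon)e_0\le\dim\mathcal X\le(s+1)(e+1)$, so for small $\epsilon$ the ratio $e/(g+1)$ is also as large as we wish.
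\end{proof}

\section{Counting Solutions of the Difference Equation}

Let $C$ be a smooth projective connected curve of genus $g$ over $\overline{\mathbb F}_\varpi$, where $\varpi>k$. Let $L$ have degree $e>2g$, and put $V=H^0(C,L)$.

\begin{lemma}\label{L:ff}
For nonzero constants $c_1,\dots,c_k$,
\[
\dim\Big\{(h,n)\in V^k\times V^k:\ \sum_{i=1}^kc_ih_in_i^{k-1}=0\Big\}\le ke+\frac{k^2e}\varpi+k(g+2).
\]
\end{lemma}

\begin{proof}
For $\theta\in H^0(L^k)^*$ let
\[
\Sigma_\theta=\{n\in V:\ \theta(n^{k-1}v)=0\text{ for all }v\in V\}.
\]
Fix $n\in V^k$ and consider the linear map $h\mapsto\sum c_ih_in_i^{k-1}$ from $V^k$ to $H^0(L^k)$. By Riemann--Roch, its kernel exceeds its cokernel in dimension by $(k-1)(1-g)\le k-1$. The cokernel is dual to $\{\theta:n\in\Sigma_\theta^k\}$. So the dimension to be estimated is at most
\[
k-1+\max_a\big(ka+\dim\{\theta:\dim\Sigma_\theta=a\}\big).
\]
Put $b=a-1-g-ke/\varpi$. It suffices to prove
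\begin{equation}\label{E:theta}
\dim\{\theta:\dim\Sigma_\theta=a\}\le k(e-b)+1.
\end{equation}
This is trivial if $b\le0$, so assume $b>0$ and fix such a $\theta$.

By Serre duality, $\theta$ is the class of an extension
\[
0\to K_C\otimes L^{-1}\to\mathcal V\to L^{k-1}\to0.
\]
A section $n$ lies in $\Sigma_\theta$ exactly when $n^{k-1}$ lifts to some $\sigma\in H^0(\mathcal V)$. Since $e>2g$, the lift is unique and depends linearly on $n^{k-1}$.

Stratify the nonzero elements of $\Sigma_\theta$ by the multiplicities of their zeros. We obtain positive integers $m_1,\dots,m_j$ and a smooth irreducible locally closed set $\mathcal Z\subset C^j$ of dimension at least $a-1$, with the following property. At each point of $\mathcal Z$ the coordinates $x_i$ are distinct, and $\sum m_ix_i$ is the divisor of some $n\in\Sigma_\theta$. After shrinking $\mathcal Z$, we may assume that $n$ varies regularly on $\mathcal Z$ and that $\sigma$ vanishes at $x_i$ to a constant order $m_i'\le(k-1)m_i$. The section $\sigma$ has no other zeros.

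Fix a point of $\mathcal Z$, and let a dot denote differentiation along a tangent vector to $\mathcal Z$ there. In a local splitting of $\mathcal V$, the components of $\sigma$ and $\dot\sigma$ in $L^{k-1}$ are $n^{k-1}$ and $(k-1)n^{k-2}\dot n$. Hence $\sigma\wedge\dot\sigma\in H^0(K_C\otimes L^{k-2})$ is divisible by $n^{k-2}$. The quotient lies in the $g$-dimensional space $H^0(K_C)$ and depends linearly on the tangent vector. So $\sigma\wedge\dot\sigma=0$ on a space of tangent vectors of dimension at least $a-1-g$. For these vectors,
\[
\dot\sigma=(k-1)\frac{\dot n}n\,\sigma.
\]
Let $t$ be a local coordinate at $x_i$. The polar part of the ratio $\dot\sigma/\sigma$ is $-m_i'\dot x_i/(t-t(x_i))$, and that of $\dot n/n$ is $-m_i\dot x_i/(t-t(x_i))$. Therefore
\[
\big((k-1)m_i-m_i'\big)\dot x_i=0.
\]
For at least $a-1-g$ indices $i$, the functional $\dot x_i$ is nonzero on our space of tangent vectors. For those indices $\varpi$ divides $(k-1)m_i-m_i'$. At most $ke/\varpi$ indices have $(k-1)m_i\ge\varpi$. Thus $m_i'=(k-1)m_i$ for at least $b$ indices.

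It follows that the effective divisor $T=\sum_i((k-1)m_i-m_i')x_i$ has at most $e-b$ distinct points and degree at most $(k-1)(e-b)$. The line subbundle of $\mathcal V$ spanned by $\sigma$ splits the extension over $L^{k-1}(-T)$. Equivalently, $\theta$ annihilates $H^0(L^k(-T))$. Such divisors $T$ depend on at most $e-b$ parameters, and for each of them $\theta$ lies in a space of dimension at most $\deg T$. This gives \eqref{E:theta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:count}]
Suppose the theorem fails. By dyadic pigeonholing there are $\beta_1,\beta_2\ge0$ with $\beta_1+\beta_2>k$ such that, along a sequence $N\to\infty$, there are $N^{\beta_1+o(1)}$ vectors $|h|\le N$ with $J_N(h)=N^{\beta_2+o(1)}$. For each such $h$, fix a set of $J_N(h)$ vectors $|n|\le N$ on which $G(n+h)-G(n)$ is constant.

Fix a large integer $l$. Let $S$ be the set of tuples $(h^i,n^{ij})_{1\le i,j\le l}$, where each $h^i$ is one of our vectors and each $n^{ij}$ lies in the set attached to $h^i$. These tuples satisfy
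\begin{equation}\label{E:sys}
G(n^{ij}+h^i)-G(n^{ij})=G(n^{i1}+h^i)-G(n^{i1}).
\end{equation}
Homogenize \eqref{E:sys} to degree $k$ with a variable $x_0$. Apply Proposition \ref{P:transfer} with $\beta=l\beta_1+l^2\beta_2$, $\beta'=l\beta_1$, and the projection to $(h^1,\dots,h^l)$. Take $\epsilon$ so small that $e>2g$ and that $\varpi$ exceeds $k$ and the absolute values of the leading coefficients $c_1,\dots,c_k$ of $G_1,\dots,G_k$. In the rest of the proof, $A$ depends only on $k$.

For $h\in V^k$ let
\[
\rho(h)=\dim\Big\{n\in V^k:\ \sum_mc_mh_mn_m^{k-1}=0\Big\}.
\]
Let $d_i$ be the dimension of the projection of $\mathcal X$ to $h^i$, and let $\rho_i$ be the generic value of $\rho$ on that projection. Lemma \ref{L:ff} and part (3) of Proposition \ref{P:transfer} give
\begin{equation}\label{E:di}
d_i+\rho_i\le(k+A\epsilon)e,\qquad\sum_id_i\ge(l\beta_1-A)e.
\end{equation}

Now fix $x_0$, $h^i$ and $n^{i1}$. For $j>1$, \eqref{E:sys} is a system of scalar equations of degree at most $k-1$ in the coordinates of $n^{ij}\in V^k$. Its part of degree $k-1$ is $k\sum_mc_mh^i_m(n^{ij}_m)^{k-1}$. Intersecting the projective closure of the solution set with the hyperplane at infinity shows that the solution set has dimension at most $\rho(h^i)$. Hence
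\[
(l^2\beta_2-\epsilon)e\le\dim\mathcal X\le(1+2kl)(e+1)+l\sum_i\rho_i,
\]
so $\sum_i\rho_i\ge(l\beta_2-A)e$. With \eqref{E:di} this yields $l(\beta_1+\beta_2)\le l(k+A\epsilon)+A$. That is false for large $l$ and small $\epsilon$.
\end{proof}

\section{Improving Properties for $\M_N$}

From now until \S9 we assume $d\ge2k+1$. For $I\subset\{1,\dots,d\}$ put $F_I(n)=\sum_{i\in I}F_i(n_i)$. For a function $u$ on $\Z^I\times\Z$ define
\[
\T_Iu(x,z)=\sum_{n\in\Z^I:\ |n|\le N}u(x-n,z-F_I(n)),\qquad\|u\|_{p,a}=\big\|\,\|u(x,z)\|_{\ell^a_z}\big\|_{\ell^p_x}.
\]
Any further variables are treated as parameters. Then $\T_I\T_{I'}=\T_{I\cup I'}$ for disjoint $I$ and $I'$, and
\begin{equation}\label{E:factor}
\M_Nf(x)=N^{k-d}\big\|\T_{\{1,\dots,d\}}(|f|\otimes\delta_0)(x,\cdot)\big\|_{\ell^\infty}.
\end{equation}
The triangle inequality gives
\begin{equation}\label{E:triv}
\|\T_Iu\|_{\infty,a}\le\|u\|_{1,a},\qquad1\le a\le\infty.
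\end{equation}

\begin{lemma}\label{L:blocks}
Let $\epsilon>0$ and $p_1=\frac{2k+1}{k+1}$. If $|I|=k$, then
\begin{equation}\label{E:block}
\|\T_Iu\|_{2,2}\le AN^{k/2+\epsilon}\|u\|_{2,1},\qquad\|\T_Iu\|_{2,\infty}\le AN^{k/2+\epsilon}\|u\|_{2,2}.
\end{equation}
If $|I|=1$, then
\begin{equation}\label{E:step}
\|\T_Iu\|_{p_1',p_1'}\le AN^{k/(2k+1)+\epsilon}\|u\|_{p_1,p_1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $|I|=k$ and take $G=F_I$. Expanding the square gives
\[
\|\T_Iu\|_{2,2}^2\le\sum_{|y-y'|\le2N}\|u(y,\cdot)\|_{\ell^1}\|u(y',\cdot)\|_{\ell^1}J_{2N}(y-y').
\]
Young's inequality and Theorem \ref{T:count} prove the first estimate in \eqref{E:block}. The second is its dual, since $\T_I^*$ is conjugate to $\T_I$ by a reflection.

Now let $I=\{i\}$ and $\Gamma(n)=(n,F_i(n))$. For finite sets $E_1,E_2\subset\Z^2$, join $w\in E_2$ to $w-\Gamma(n)\in E_1$ whenever $|n|\le N$. This bipartite graph has $K=\langle\T_I1_{E_1},1_{E_2}\rangle$ edges, and we may assume $K>0$. Successively delete vertices of $E_j$ whose degree is less than $K/(2|E_j|)$, for $j=1,2$. This removes fewer than $K$ edges, so some vertex of $E_2$ survives. From it there are at least
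\[
\Big(\frac K{2|E_2|}\Big)^{k+1}\Big(\frac K{2|E_1|}\Big)^k
\]
walks of length $2k+1$, all ending in $E_1$. The displacement of such a walk is
\[
-\Gamma(n_0)+\sum_{j=1}^k\big(\Gamma(n_j+h_j)-\Gamma(n_j)\big).
\]
Given the endpoint and $h$, the first coordinate determines $n_0$. The second coordinate then leaves at most $J_{2N}(h)$ choices of $(n_1,\dots,n_k)$, where now $G(n)=\sum_jF_i(n_j)$. By Theorem \ref{T:count}, each endpoint is reached at most $AN^{k+\epsilon}$ times. Therefore
\[
K^{2k+1}\le AN^{k+\epsilon}|E_1|^{k+1}|E_2|^{k+1},
\]
which is \eqref{E:step} tested on indicator functions.

For general $u,v$ of norm one in $\ell^{p_1}(\Z^2)$, split both into dyadic level sets. The parts of size below $N^{-C}$ have small $\ell^{p_1'}$ norm. For large $C$ they contribute $O(1)$ to $\langle\T_Iu,v\rangle$, since $\T_I$ has norm at most $2N+1$ on $\ell^{p_1'}$ and on $\ell^{p_1}$. Only $O(\log N)$ levels remain, and \eqref{E:step} follows.
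\end{proof}

\begin{prop}\label{P:end}
Let $p=\frac d{d-k}$. Then $\|\M_N\|_{\ell^p\to\ell^{p'}}\le AN^{2k-d+\epsilon}$ for every $\epsilon>0$.
\end{prop}

\begin{proof}
We use mixed-norm interpolation \cite{BP}. Interpolate \eqref{E:block}, with weight $2k/d$, against \eqref{E:triv} for $a=1$ and for $a=\infty$. For $|I|=k$ this gives
\begin{equation}\label{E:ends}
\|\T_Iu\|_{p',p}\le AN^{k^2/d+\epsilon}\|u\|_{p,1},\qquad\|\T_Iu\|_{p',\infty}\le AN^{k^2/d+\epsilon}\|u\|_{p,p'}.
\end{equation}
Next interpolate \eqref{E:step}, with weight $(2k+1)/d$, against \eqref{E:triv} with a variable exponent $a$. For $|I|=1$ this gives
\begin{equation}\label{E:mid}
\|\T_Iu\|_{p',\,d/(j-1)}\le AN^{k/d+\epsilon}\|u\|_{p,\,d/j},\qquad k+1\le j\le d-k.
\end{equation}

Apply the first estimate in \eqref{E:ends} to $k$ coordinates. Then apply \eqref{E:mid} with $j=d-k,\dots,k+1$ to the next $d-2k$ coordinates. Finally apply the second estimate in \eqref{E:ends} to the last $k$ coordinates. The exponent in $z$ passes through
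\[
1,\quad\frac d{d-k},\quad\frac d{d-k-1},\quad\dots,\quad\frac dk,\quad\infty.
\]
After the coordinates in a set $I'$ have been treated, we measure the function in $\ell^p(\Z^{(I')^c};\ell^{p'}(\Z^{I'};\ell^a_z))$. These steps compose because $p\le p'$: Minkowski's inequality moves the $\ell^p$ norm in the next coordinates outside the $\ell^{p'}$ norm in the earlier ones. The product of the constants is $AN^{k+d\epsilon}$, and \eqref{E:factor} finishes the proof.
\end{proof}

\section{Decomposition of $\M_N$ and $\ell^2$-Bounds}

Fix a smooth $\varphi$ with $1_{[-1,1]}\le\varphi\le1_{[-2,2]}$, put $\Phi(t)=\prod_i\varphi(t_i)$, and set
\[
T_{N,\theta}f(x)=N^{-d}\sum_n\Phi(n/N)\,\ee(\theta F(n))f(x-n).
\]
For a reduced fraction $b/q\in\Q/\Z$ and $u\in\mathbb R$, write $B=q(1+|u|)$. Let $\mathfrak m_N$ be the set of $\theta\in\mathbb R/\Z$ that are not of the form $b/q+uN^{-k}$ with $B\le N^{1/3}$. For $f\ge0$, orthogonality gives $\M_Nf\le\mathscr C_Nf+\mathscr R_Nf$, where
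\begin{align*}
\mathscr C_Nf&=\sum_{b/q}\int_{B\le N^{1/3}}|T_{N,\,b/q+uN^{-k}}f|\,du,\\
\mathscr R_Nf&=N^k\sup_{\lambda\in\Z}\Big|\int_{\mathfrak m_N}T_{N,\theta}f\;\ee(-\lambda\theta)\,d\theta\Big|.
\end{align*}

\begin{lemma}\label{L:minor}
There is $\delta>0$ such that $\|\mathscr R_N\|_{\ell^2\to\ell^2}\le AN^{-\delta}$.
\end{lemma}

\begin{proof}
By Dirichlet's theorem and Weyl's inequality \cite[Lemma 2.4]{Vaughan}, there is $\delta>0$ such that
\begin{equation}\label{E:Weyl}
\Big|\sum_n\varphi(n/N)\,\ee(\theta F_i(n)-\xi n)\Big|\le AN^{1-2\delta}\qquad(\theta\in\mathfrak m_N,\ \xi\in\mathbb R).
\end{equation}
Split the coordinates into sets $I_1,I_2,I_3$ of sizes $k$, $d-2k$ and $k$. Let $\widetilde\T_I$ be $\T_I$ with the sharp cutoff replaced by $\prod_{i\in I}\varphi(n_i/N)$. It is dominated by $\T_I$ at scale $2N$, so it obeys \eqref{E:block}. Let $\Pi$ be the Fourier projection in $z$ to the frequencies $-\mathfrak m_N$. Then
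\[
\mathscr R_Nf(x)=N^{k-d}\big\|\widetilde\T_{I_3}\,\Pi\widetilde\T_{I_2}\,\widetilde\T_{I_1}(f\otimes\delta_0)(x,\cdot)\big\|_{\ell^\infty}.
\]
The set $I_2$ is nonempty, so \eqref{E:Weyl} and Plancherel's theorem bound the $\ell^2$ norm of $\Pi\widetilde\T_{I_2}$ by $AN^{d-2k-2\delta}$. By \eqref{E:block}, each outer factor costs $AN^{k/2+\delta/2}$.
\end{proof}

\begin{lemma}\label{L:major}
For every $\epsilon>0$, uniformly in $b/q$ and $u$,
\[
\Big\|\sup_{N\ge B^3}|T_{N,\,b/q+uN^{-k}}f|\Big\|_{\ell^2}\le AB^{-d/k+\epsilon}\|f\|_{\ell^2}.
\]
\end{lemma}

\begin{proof}
By Poisson summation, the symbol of the operator is
\[
m_N(\xi)=\sum_{\ell\in\Z^d}\mathfrak g(\ell)\widehat{\psi_N}\big(N(\xi-\ell/q)\big),
\]
where
\[
\mathfrak g(\ell)=q^{-d}\sum_{n\bmod q}\ee\Big(\frac{bF(n)-\ell\cdot n}q\Big),\qquad\psi_N(t)=\Phi(t)\,\ee\big(uN^{-k}F(Nt)\big).
\]
Hua's estimate \cite[Theorem 7.1]{Vaughan} gives $|\mathfrak g|\le Aq^{-d/k+\epsilon}$. Van der Corput's lemma gives $|\widehat{\psi_N}|\le A(1+|u|)^{-d/k}$. Also $\widehat{\psi_N}$ is uniformly Lipschitz, and $|\widehat{\psi_N}(\zeta)|\le A_j((1+|u|)/|\zeta|)^j$ for every $j$.

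Given $\xi$, let $\ell/q$ be a nearest point of $q^{-1}\Z^d$, and put $\zeta=\xi-\ell/q$ and $\mathfrak G(\xi)=\mathfrak g(\ell)$. Let $\chi$ be a smooth function supported in $(-\frac12,\frac12)^d$ with $\chi(0)=1$. The terms of $m_N$ with other values of $\ell$ total at most $A(B/N)^{d+1}\le AB^{-d/k}/N$. Hence
\begin{multline*}
\big|m_N(\xi)-\mathfrak G(\xi)\widehat{\psi_N}(0)\chi(N\zeta)\big|\\
\le Aq^{-d/k+\epsilon}\min\Big\{(1+|u|)^{-d/k},\ N|\zeta|,\ \frac{1+|u|}{N|\zeta|}\Big\}+\frac{AB^{-d/k}}N.
\end{multline*}
The sum of the squares over dyadic $N$ is at most $AB^{-2d/k+3\epsilon}$. By Plancherel's theorem, these differences satisfy the required maximal bound.

The multiplier $\xi\mapsto\chi(N\zeta)$ has kernel $(q/N)^d\check\chi(n/N)1_{q\Z^d}(n)$. Since $N\ge q$, it is dominated by the Hardy--Littlewood maximal operator along $q\Z^d$. The multiplier $\mathfrak G$ does not depend on $N$. So the remaining term has maximal norm at most $A\|\mathfrak G\|_\infty\sup_N|\widehat{\psi_N}(0)|\le AB^{-d/k+\epsilon}$.
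\end{proof}

\section{Sparse Domination for $\sup_N\M_N$}

With $N'$ ranging over dyadic integers, set
\[
\HL_Nf(x)=\sup_{N'\ge N}(N')^{-d}\sum_{|y|\le2N'}|f(x-y)|.
\]
For a finite set $E$ and $a>0$, let $\M^a1_E(x)$ be the supremum of $\M_N1_E(x)$ over those $N$ with $\HL_N1_E(x)\le a$. An empty supremum is zero.

\begin{prop}\label{P:key}
If $2\le s<d/k$, then $\|\M^a1_E\|_{\ell^s}\le Aa^{1-2/s}|E|^{1/s}$.
\end{prop}

\begin{proof}
Let $\Omega_N=\{\HL_N1_E\le a\}$. On $\Omega_N$ we have $|T_{N,\theta}1_E|\le a$ for all $\theta$. Combining this with Lemma \ref{L:major} gives
\[
\big\|\sup_N1_{\Omega_N}\mathscr C_N1_E\big\|_{\ell^s}\le Aa^{1-2/s}|E|^{1/s}\sum_{q\ge1}q\int_{\mathbb R}\big(q(1+|u|)\big)^{-2d/(ks)+\epsilon}\,du.
\]
For small $\epsilon$ the right side is finite, because $2d/(ks)>2$.

It remains to estimate $v_N=1_{\Omega_N}\max(0,\M_N1_E-\mathscr C_N1_E)$. Since $v_N\le\mathscr R_N1_E$, Lemma \ref{L:minor} gives $\|v_N\|_{\ell^2}\le AN^{-\delta}|E|^{1/2}$. Put $s_0=d/k$ and tile $\Z^d$ by cubes $Q$ of side $N$. If $Q$ meets $\Omega_N$, then $|E\cap3Q|\le aN^d$. Since $v_N\le\M_N1_{E\cap3Q}$ on $Q$, Proposition \ref{P:end} gives
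\[
\sum_Qv_N^{s_0}\le AN^{\epsilon-d(s_0-2)}|E\cap3Q|^{s_0-1}\le AN^\epsilon a^{s_0-2}|E\cap3Q|,
\]
where the sum on the left runs over the points of $Q$. Sum over the cubes and apply H\"older's inequality between the exponents $2$ and $s_0$. For small $\epsilon$ we get $\|v_N\|_{\ell^s}\le AN^{-\delta'}a^{1-2/s}|E|^{1/s}$ with $\delta'>0$. This is summable over dyadic $N$.
\end{proof}

When $a=5^d$, every $N$ is admitted in $\M^a$. Taking $s=2$ and $E$ a cube of side $10N$, we deduce
\begin{equation}\label{E:infty}
\sup_N\|\M_N\|_{\ell^\infty\to\ell^\infty}\le A.
\end{equation}

\begin{lemma}\label{L:local}
Let $(\frac1p,\frac1r)\in\mathcal R(d,k)$ and $a>0$. Let $Q$ be a cube, and let $f\ge0$ satisfy $\sum_{\Z^d}f^p\le a^p|Q|$. Define
\[
\M^\sharp f(x)=\sup\{\M_Nf(x):\ \HL_N(f^p)(x)\le a^p\}.
\]
Then $\ave{\M^\sharp f}_{Q,r'}\le Aa$.
\end{lemma}

\begin{proof}
First let $0<b\le1$ and $|E|\le b|Q|$, and consider the estimate
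\begin{equation}\label{E:rest}
\ave{\M^b1_E}_{Q,r'}\le Ab^{1/p}.
\end{equation}
It holds at $(\frac1p,\frac1r)=(\frac1{s'},\frac1{s'})$ for $2\le s<d/k$ by Proposition \ref{P:key}, and at $(0,1)$ by \eqref{E:infty}. By H\"older's inequality, the set of pairs for which it holds is convex and is stable under decreasing $\frac1r$. So \eqref{E:rest} holds throughout $\mathcal R(d,k)$.

Now normalize $a=1$. Write $f\le1+\sum_{j\ge0}2^{j+1}1_{E_j}$, where $E_j=\{f>2^j\}$. With $b_j=2^{-jp}$ we have $|E_j|\le b_j|Q|$ and
\[
\M^\sharp f\le A+\sum_j2^{j+1}\M^{b_j}1_{E_j}.
\]
Since $\mathcal R(d,k)$ is open, we may apply \eqref{E:rest} at $(\frac1p+\eta,\frac1r)$ for some $\eta>0$. The resulting series $\sum_j2^jb_j^{1/p+\eta}$ converges.
\end{proof}

\begin{proof}[Proof of \eqref{E:imp} and \eqref{E:sp}]
We may assume $f,g\ge0$. For \eqref{E:imp}, tile $\Z^d$ by cubes $Q$ of side $N$. On $Q$ we have $\M_Nf=\M_N(f1_{3Q})$. Apply Lemma \ref{L:local} to $f1_{3Q}$ with $a=3^d\ave f_{3Q,p}$, for which the scale $N$ is admitted everywhere. This gives $\ave{\M_Nf}_{Q,r'}\le A\ave f_{3Q,p}$. Since $r'\ge p$, summing over $Q$ proves \eqref{E:imp}.

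For \eqref{E:sp}, let $Q$ be a dyadic cube of side $\ell(Q)$. Put $f_Q=f1_{3Q}$ and $a=A_0\ave f_{3Q,p}$. We may assume $a>0$. By the Hardy--Littlewood inequality, if $A_0$ is large then the set
\[
U=\{x\in Q:\ \HL_1(f_Q^p)(x)>a^p\}
\]
has at most $|Q|/2$ points. Let $Q'$ range over the maximal dyadic cubes in $U$. The parent of each $Q'$ contains a point outside $U$. Hence $\HL_N(f_Q^p)(x)\le2^da^p$ whenever $x\in Q'$ and $N>\ell(Q')$. The same bound holds for all $N$ when $x\in Q\setminus U$. By Lemma \ref{L:local}, with $2^{d/p}a$ in place of $a$, and H\"older's inequality,
\[
\Big\langle\sup_{N\le\ell(Q)}\M_Nf,\,g1_Q\Big\rangle\le A\ave f_{3Q,p}\ave g_{3Q,r}|3Q|+\sum_{Q'}\Big\langle\sup_{N\le\ell(Q')}\M_Nf,\,g1_{Q'}\Big\rangle.
\]
Cover the support of $g$ by dyadic cubes of side $N_0$ and iterate this inequality. The iteration terminates. The sets $Q\setminus U$ that arise are pairwise disjoint, so the cubes $3Q$ form a sparse family. Letting $N_0\to\infty$ proves \eqref{E:sp}.
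\end{proof}

\begin{proof}[Proof of boundedness in Theorem \ref{T:max}]
Let $\frac d{d-k}<s<\infty$. Choose $(\frac1p,\frac1r)\in\mathcal R(d,k)$ close to $(\frac1s,\frac1{s'})$, with $p<s$ and $r<s'$. Every sparse form is at most
\[
A\sum_x\big(\HL_1(|f|^p)(x)\big)^{1/p}\big(\HL_1(|g|^r)(x)\big)^{1/r}\le A\|f\|_{\ell^s}\|g\|_{\ell^{s'}}.
\]
By \eqref{E:sp}, $\sup_N\M_N$ is bounded on $\ell^s$, and hence so is $\sup_\lambda|\mathscr A_\lambda|$. The case $s=\infty$ is \eqref{E:infty}.
\end{proof}

\section{Counterexamples}

It remains to prove the negative assertions of Theorems \ref{T:max} and \ref{T:sparse}.

For $x\ne0$, choosing $\lambda=\sum_i|x_i|^k$ gives
\[
\sup_\lambda\mathscr A_\lambda\delta_0(x)\ge A^{-1}|x|^{k-d}.
\]
This function lies in $\ell^p(\Z^d)$, for finite $p$, only if $p(d-k)>d$. That condition is $p>\frac d{d-k}$ when $d>k$, and it fails for every $p\le2$ when $d\le2k$. The proof of Theorem \ref{T:max} is complete.

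Suppose \eqref{E:imp} holds for all $N$. Since $\M_N\delta_0=N^{k-d}$ on $[-N,N]^d$, we get $N^{k-d}\le AN^{-d/p}$. Thus $\frac1p+\frac kd\le1$.

Next, $F$ takes $O(N^k)$ values on $[-N,N]^d$. So for large $N$ it is constant on some set $E\subset\Z^d\cap[-N,N]^d$ whose size is comparable to $N^{d-k}$. Then $\M_N1_{-E}(0)\ge A^{-1}$, and \eqref{E:imp} gives
\[
1\le AN^{d(1/r'-1/p)+(d-k)/p}.
\]
Thus $\frac1r+\frac k{pd}\le1$, which completes the proof of Theorem \ref{T:sparse}.

\begin{thebibliography}{99}
\bibitem{ADK} D. Abramovich, J. Denef, and K. Karu, \emph{Weak toroidalization over non-closed fields}, Manuscripta Math. 142 (2013).
\bibitem{ACHK} T. Anderson, B. Cook, K. Hughes, and A. Kumchev, \emph{Improved $\ell^p$-boundedness for integral $k$-spherical maximal functions}, Discrete Anal. (2018).
\bibitem{BP} A. Benedek and R. Panzone, \emph{The spaces $L^P$, with mixed norm}, Duke Math. J. 28 (1961).
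\bibitem{BFP} F. Bernicot, D. Frey, and S. Petermichl, \emph{Sharp weighted norm estimates beyond Calder\'on--Zygmund theory}, Anal. PDE 9 (2016).
\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
\bibitem{CP} F. Campana and M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).
\bibitem{Christ} M. Christ, \emph{Convolution, curvature, and combinatorics: a case study}, Int. Math. Res. Not. (1998).
\bibitem{DHV} S. Dendrinos, K. Hughes, and M. Vitturi, \emph{Some subcritical estimates for the $\ell^p$-improving problem for discrete curves}, arXiv:2012.06247.
\bibitem{Hooley} C. Hooley, \emph{On Hypothesis $K^*$ in Waring's problem}, in Sieve Methods, Exponential Sums, and their Applications in Number Theory, Cambridge Univ. Press, 1997.
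\bibitem{Hughes} K. Hughes, \emph{Maximal functions and ergodic averages related to Waring's problem}, Israel J. Math. 217 (2017).
\bibitem{Ionescu} A. Ionescu, \emph{An endpoint estimate for the discrete spherical maximal function}, Proc. Amer. Math. Soc. 132 (2004).
\bibitem{Kesler} R. Kesler, \emph{$\ell^p(\Z^d)$-improving properties and sparse bounds for discrete spherical maximal averages}, arXiv:1805.09925.
\bibitem{KLM} R. Kesler, M. Lacey, and D. Mena, \emph{Sparse bounds for the discrete spherical maximal functions}, arXiv:1810.02240.
\bibitem{Kollar} J. Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.
\bibitem{LL} X. Lai and S. Liu, \emph{Endpoint weak-type bounds for the discrete spherical maximal function}, arXiv:2612.26937.
\bibitem{LX} B. Lehmann and J. Xiao, \emph{Positivity functions for curves on algebraic varieties}, Algebra Number Theory 13 (2019).
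\bibitem{Magyar} A. Magyar, \emph{Diophantine equations and ergodic theorems}, Amer. J. Math. 124 (2002).
\bibitem{MSW} A. Magyar, E. M. Stein, and S. Wainger, \emph{Discrete analogues in harmonic analysis: spherical averages}, Ann. of Math. 155 (2002).
\bibitem{McKinnon} D. McKinnon, \emph{Vojta's conjecture implies the Batyrev--Manin conjecture for K3 surfaces}, arXiv:1011.5825.
\bibitem{Oberlin} D. Oberlin, \emph{Two discrete fractional integrals}, Math. Res. Lett. 8 (2001).
\bibitem{OAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, OpenAI Math Release preprint, December 11, 2026. Theorem A is cited as reported in \cite{ZZ} and arXiv:2612.24983.
\bibitem{Pasten} H. Pasten, \emph{Arithmetic derivatives through geometry of numbers}, Canad. Math. Bull. 65 (2022).
\bibitem{Peyre} E. Peyre, \emph{Libert\'e et accumulation}, Doc. Math. 22 (2017).
\bibitem{Sawin} W. Sawin, \emph{The asymptotic in Waring's problem over function fields via a singular locus in the circle method}, preprint, 2024.
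\bibitem{Vaughan} R. C. Vaughan, \emph{The Hardy--Littlewood Method}, 2nd ed., Cambridge Univ. Press, 1997.
\bibitem{Vojta} P. Vojta, \emph{A more general abc conjecture}, Int. Math. Res. Not. (1998).
\bibitem{ZZ} L. Zhang and W. Zhang, \emph{Bourgain's conjecture for the two-torus via Vojta's height inequality}, arXiv:2612.21341.
\end{thebibliography}

\end{document}
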